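\documentclass[a4paper,twoside]{amsart}

\usepackage{amssymb, mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalise]{cleveref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\sgn}{\operatorname{sgn}}
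\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\defn}[1]{\emph{#1}}

\begin{document}

\title{The Vanishing Problem for Generalised Schur Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every diagram of boxes $D$ defines a generalised Schur module, which in the column-convex case is described by the product monomial crystal. We show that for arbitrary $D$, deciding whether a given irreducible occurs in this module is polynomial-time equivalent to deciding whether a symbolic determinant is nonzero. We also show that the saturation property fails, and that no fixed stretching factor restores it. The same construction disproves the maximality conjecture for bipartite rigidity matroids. It shows that independence in the matroid of rank three matrix completion, and in the generic rigidity matroid of any dimension $d \geq 5$, is at least as hard as identity testing for arithmetic formulas.
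\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $D$ be a diagram, meaning a finite set of boxes in the plane, and let $\scS_D(V)$ be its generalised Schur module. This is a direct sum of irreducible $\GL(V)$-modules $\scS_\lambda(V)$, with multiplicities $c_D^\lambda$ which include the Littlewood-Richardson coefficients. We ask for which partitions $\lambda$ the multiplicity $c_D^\lambda$ is nonzero. Our main theorem converts any square matrix of arithmetic formulas into a pair $(D, \lambda)$, in such a way that $c_D^\lambda$ vanishes exactly when the determinant does. The construction also applies to matrix completion and to the rigidity of frameworks. Two lines of work lead to these results, and we describe them in turn.

The first is the problem of decomposing the modules of an arbitrary diagram, which goes back to James and Peel \cite{JP79}. Rules are known for skew shapes, for percentage-avoiding diagrams \cite{RS98,Mag98}, and for forests \cite{Liu12}. When $D$ is column-convex, Gibson \cite{Gib19} showed that the crystal of $\scS_D(V)$ is a product monomial crystal, whose character is given by a Demazure-type formula. These are the crystals which govern the representations of truncated shifted Yangians \cite{KTWWY19,KLLPW26}. For general $D$, a conjectural geometric answer of Liu was disproved by Pawlowski \cite{Paw18}.

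For Littlewood-Richardson coefficients, vanishing is far better understood than the values themselves. By the saturation theorem of Knutson and Tao \cite{KT99}, a coefficient is nonzero as soon as one of its stretches is. Vanishing is therefore described by Horn's inequalities, and can be decided in polynomial time \cite{DM06}. One might hope that this description survives for all diagrams. Write $kD$ for the diagram obtained by repeating each column of $D$ exactly $k$ times. Our first main result (\cref{theorem:main}) has the following consequences.
\begin{enumerate}
	\item Deciding whether $c_D^\lambda \neq 0$ is polynomial-time equivalent to Edmonds' problem of deciding whether a matrix of linear forms has nonzero determinant. Deciding whether $c_{kD}^{k\lambda} \neq 0$ for some $k$ is at least as hard (\cref{corollary:equivalence}).
	\item Already for partitions of the form $\lambda = (n, n, 3, \ldots, 3)$, deciding whether $c_D^\lambda \neq 0$ is at least as hard as deciding whether an arithmetic formula computes a nonzero polynomial (\cref{corollary:equivalence}).
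	\item For each $t \geq 1$ there is a pair $(D, \lambda)$ such that $c_{kD}^{k\lambda}$ is zero for $k \leq t$ and nonzero for $k > t$ (\cref{corollary:saturation}). For $t = 1$ there is an example with $61$ boxes, which comes from Pappus' theorem (\cref{example:pappus}).
\end{enumerate}
Thus a rule of Horn's type for arbitrary diagrams, if its certificates of vanishing could be checked in polynomial time, would give such certificates for all determinantal identities. By a theorem of Kabanets and Impagliazzo \cite{KI04}, this would imply superpolynomial lower bounds in complexity theory.

The second line of work concerns generic rigidity. Graphs which are generically rigid in the plane are characterised by a counting condition \cite{Lam70}, and it is a classical problem to find a combinatorial characterisation, or a deterministic polynomial-time test, in higher dimensions. The same problem arises for the $(a,b)$-birigidity matroids of Kalai, Nevo and Novik \cite{KNN16}. For $a = b$ these describe which entries of a generic matrix of rank $a$ are algebraically independent \cite{SC10}, and in general they describe the erasure patterns which a generic tensor code can correct \cite{GHKSWY17,BDGGZ24}. Combinatorial descriptions are known when $a = 1$ or $b = 1$ \cite{Whi89}, and when $a = b = 2$ \cite{Ber17}. Jackson and Tanigawa \cite{JT24} conjectured that the birigidity matroid is the freest matroid in which every $(a+1) \times (b+1)$ rectangle is a circuit. In its dual form this question goes back to Mason \cite{Mas81}, and a deterministic algorithm conditional on it was given in \cite{BCDZ25}.

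Our second main result (\cref{theorem:birigidity}) concerns every pair with $a \geq 2$ and $b \geq 3$, and so includes matrix completion in each rank at least three. We show that the conjecture is false, that the matroid changes in every positive characteristic, and that testing independence is at least as hard as identity testing for arithmetic formulas. We then prove the same hardness for generic bar-joint rigidity in each fixed dimension $d \geq 5$ (\cref{theorem:rigidity}).

The proofs rest on one construction. The nonvanishing of $c_D^\lambda$ is the nonsingularity of a linear system attached to $D$ (\cref{section:determinant}). For suitable $D$, this system evaluates a prescribed expression in sums and intersections of generic hyperplanes (\cref{section:lattice}). The other generic parameters enter only as scalars along the edges of a tree, where they can be removed. We then express arithmetic by such expressions (\cref{section:arithmetic}). This last step is von Staudt's algebra of throws, in the form used by von Neumann \cite{vN60}; see \cite{KPY23} for its use with division rings in matroid theory. Tensor products with a three-point line are used to encode intersections of subspaces in \cite{BGILPS25}, and failures of saturation for specially chosen quiver representations appear in \cite{Chi09}. In our setting no special position may be imposed, since every vector is generic and only the diagram can be chosen.

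Identity testing is widely expected to have a deterministic polynomial-time algorithm, so the hardness results do not say that no efficient rule exists. They say what such a rule would have to accomplish. The counterexamples are unconditional. We do not decide whether saturation holds for column-convex diagrams, and our construction says nothing about rigidity in dimensions three and four.

\section{Background} \label{section:background}

\subsection{Modules associated to diagrams}

We write $[n] = \{1, \ldots, n\}$. A \defn{diagram} is a subset $D \subseteq [m] \times [n]$, where the box $(i,j)$ lies in row $i$ and column $j$. A partition is identified with its Young diagram, and $D^\top$ denotes the transpose of $D$. The \defn{stretch} $kD$ replaces each column by $k$ copies of itself, so that $k\lambda$ has its usual meaning.

Number the boxes of $D$ by $[N]$. Let $R_D$ and $C_D$ be the subgroups of $\fS_N$ preserving each row and each column respectively, and set
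\[
	\sfr_D = \sum_{\sigma \in R_D} \sigma, \qquad \sfc_D = \sum_{\sigma \in C_D} \sgn(\sigma)\, \sigma .
\]
The \defn{generalised Specht module} is $\Sigma_D = \bbC[\fS_N]\, \sfr_D \sfc_D$, and the \defn{generalised Schur module} is $\scS_D(V) = V^{\otimes N} \otimes_{\bbC[\fS_N]} \Sigma_D$. For a partition $\lambda$ of $N$, let $c_D^\lambda$ be the multiplicity of $\Sigma_\lambda$ in $\Sigma_D$. By Schur-Weyl duality it is also the multiplicity of $\scS_\lambda(V)$ in $\scS_D(V)$, whenever $\lambda$ has at most $\dim V$ parts. The element $\sfc_\lambda \sfr_\lambda$ is a nonzero multiple of a primitive idempotent belonging to $\Sigma_\lambda$, and therefore
\begin{equation} \label{equation:multiplicity}
	c_D^\lambda = \dim \left( \sfc_\lambda \sfr_\lambda\, \bbC[\fS_N]\, \sfr_D \sfc_D \right).
\end{equation}
As the input to an algorithm, a diagram or partition is given by its list of boxes.

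\subsection{Identity testing}

An \defn{arithmetic formula} is an expression built from variables $x_1, \ldots, x_r$ and the constant $1$ using addition, negation and multiplication. It may be evaluated in any ring, keeping the order of each product. Its \defn{size} is the number of symbols needed to write it. An integer with $l$ binary digits has a formula of size $O(l)$, by Horner's rule.

\defn{Formula identity testing} is the problem of deciding whether an arithmetic formula, evaluated at commuting variables over $\bbQ$, gives a nonzero polynomial. \defn{Edmonds' problem} \cite{Edm67} is to decide whether a square matrix of affine-linear forms with integer coefficients has nonzero determinant. Both are solved in randomised polynomial time by evaluating at a random point. Unless stated otherwise, a \defn{reduction} is a deterministic polynomial-time map from instances of one problem to instances of another which preserves the answer.

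For either problem, suppose that vanishing always has a certificate which can be checked in polynomial time. The argument of \cite{KI04} then shows that either $\mathsf{NEXP} \not\subseteq \mathsf{P/poly}$, or the permanent has no arithmetic formulas of polynomial size. We use this only to interpret our results.

\subsection{Division algebras} \label{section:division}

Throughout, $K$ is an infinite field, and $F$ is a finite-dimensional division algebra with centre $K$. The case $F = K$ is allowed. The column vectors $F^b$ form a right vector space, on which a row vector $v \in F^{1 \times b}$ acts as a linear form. A list of row vectors in $F^{1 \times b}$ is in \defn{general position} if any $b$ of them form an invertible matrix.

Parameters in $K$ or $F$ range over an affine space over $K$, in which any two nonempty Zariski-open sets meet. General position is a nonempty open condition. The injectivity or surjectivity of a linear map depending polynomially on the parameters is an open condition. So if such a map is injective or surjective for some choice of vectors, then it is so for a choice in general position.

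For each $k \geq 1$ we fix a division algebra $F_k$ with centre $\bbQ$ such that $F_k \otimes_\bbQ \bbC \cong \Mat_k(\bbC)$. Then $F_k$ is Zariski dense in $\Mat_k(\bbC)$. It is noncommutative for $k \geq 2$.

\section{A determinant for each multiplicity} \label{section:determinant}

\subsection{The criterion}

Let $D$ be a diagram and $\lambda$ a partition with the same number of boxes. In commuting variables $u_{ip}$ and $v_{jq}$, define
\[
	\Delta_{D,\lambda} = \det \left( u_{ip} v_{jq} \right)_{(i,j) \in D,\ (p,q) \in \lambda}.
\]
The following criterion is a form of skew Howe duality \cite{How95}. We give a direct proof.

\begin{Theorem} \label{theorem:criterion}
	The multiplicity $c_D^\lambda$ is nonzero if and only if the polynomial $\Delta_{D,\lambda}$ is nonzero.
\end{Theorem}
\begin{proof}
	Number the boxes of both $D$ and $\lambda$ by $[N]$, and expand the determinant as a sum over $\sigma \in \fS_N$. The monomial in the $u_{ip}$ belonging to $\sigma$ records how many boxes of each row of $D$ are sent to each row of $\lambda$. This is the same information as the double coset $R_\lambda \sigma R_D$. Likewise the monomial in the $v_{jq}$ records $C_\lambda \sigma C_D$. Hence $\Delta_{D,\lambda} = 0$ if and only if the sums
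	\[
		\kappa(x,y) = \sum_{\sigma \in R_\lambda x R_D \,\cap\, C_\lambda y C_D} \sgn(\sigma)
	\]
	vanish for all $x, y \in \fS_N$.

	The element $\sfr_\lambda x \sfr_D$ is a nonzero multiple of the sum of the elements of $R_\lambda x R_D$. The element $\sfc_D y^{-1} \sfc_\lambda$ is a nonzero multiple of the sum of $\sgn(\sigma) \sigma^{-1}$ over $\sigma \in C_\lambda y C_D$. So if $\tau$ denotes the coefficient of the identity, then $\kappa(x,y)$ is a nonzero multiple of
	\[
		\tau(\sfr_\lambda x \sfr_D \sfc_D y^{-1} \sfc_\lambda) = \tau(\sfc_\lambda \sfr_\lambda\, x\, \sfr_D \sfc_D\, y^{-1}).
	\]
	This vanishes for all $y$ exactly when $\sfc_\lambda \sfr_\lambda x \sfr_D \sfc_D = 0$. The claim follows from \cref{equation:multiplicity}.
\end{proof}

\begin{Remark}
	In type $A$, the multiplicity of $\cB(\mu)$ in the product monomial crystal $\cM(\bR)$ is $c_D^\mu$ for a column-convex diagram $D$ depending on $\bR$ \cite[Section~6]{Gib19}. So \cref{theorem:criterion} gives a randomised polynomial-time test for whether $\cB(\mu)$ occurs in $\cM(\bR)$.
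\end{Remark}

\subsection{Hook shapes}

Let $D \subseteq [m] \times [n]$, and fix integers $a \leq m$ and $b \leq n$. The \defn{$(a,b)$-hook} is the partition $(n^a, b^{m-a})$, consisting of the first $a$ rows and the first $b$ columns of $[m] \times [n]$. It has $an + bm - ab$ boxes.

\begin{Definition} \label{definition:placement}
	A \defn{placement} $(u,v)$ assigns a row vector $u_i \in F^{1 \times a}$ to each row $i$, and a row vector $v_j \in F^{1 \times b}$ to each column $j$. We require that at least one of $u$ and $v$ has all its entries in $K$. The \defn{birigidity map} of the placement is the right $F$-linear map
	\[
		\rho_D(u,v) \colon (F^a)^n \times (F^b)^m \to F^D,
		\qquad
		(\alpha, \beta) \mapsto \left( u_i \alpha_j + v_j \beta_i \right)_{(i,j) \in D}.
	\]
\end{Definition}

Since the entries of $u$ commute with those of $v$, every matrix $X \in F^{a \times b}$ gives a \defn{trivial} element of the kernel, with coordinates
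\begin{equation} \label{equation:trivial}
	\alpha_{jp} = \sum_q v_{jq} X_{pq}, \qquad \beta_{iq} = - \sum_p u_{ip} X_{pq}.
\end{equation}
If $u$ is in general position, then $X$ is determined by the vectors $\beta_i$ on any $a$ rows, and these may be prescribed freely.

\begin{Lemma} \label{lemma:hook}
	Let $\lambda$ be the $(a,b)$-hook, and suppose that $|D| = |\lambda|$. For every $k \geq 1$:
	\begin{enumerate}
		\item $c_{kD}^{k\lambda} \neq 0$ if and only if $\rho_D(u,v)$ is surjective for some $u$ over $\bbQ$ and $v$ over $F_k$.
		\item $c_{kD^\top}^{k\lambda^\top} \neq 0$ if and only if $\rho_D(u,v)$ is surjective for some $u$ over $F_k$ and $v$ over $\bbQ$.
	\end{enumerate}
\end{Lemma}
\begin{proof}
	By \cref{theorem:criterion}, we have $c_D^\lambda \neq 0$ exactly when there are invertible complex matrices $U$ and $V$, of sizes $m$ and $n$, such that $X \mapsto (U X V^\top)|_D$ is surjective on the matrices $X$ supported on $\lambda$. Such an $X$ is the sum of an arbitrary matrix supported on the first $a$ rows and one supported on the first $b$ columns. Hence the matrices $UXV^\top$ are exactly those of the form $(u_i \alpha_j + v_j \beta_i)$, where $u$ consists of the first $a$ columns of $U$, and $v$ of the first $b$ columns of $V$. So $c_D^\lambda \neq 0$ if and only if $\rho_D(u,v)$ is surjective for some complex placement.

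	Apply this to $kD$ and $k\lambda$, which is the $(a, kb)$-hook in $[m] \times [kn]$. The $k$ vectors placed on the copies of column $j$ form a $k \times kb$ matrix, which we regard as a row vector $v_j \in \Mat_k(\bbC)^{1 \times b}$. The map $\rho_D(u,v)$, with unknowns in $\Mat_k(\bbC)$, is then a direct sum of $k$ copies of the birigidity map of $kD$, one for each column of the unknown matrices. Its surjectivity is an open condition, which may be tested on the dense subsets $\bbQ \subseteq \bbC$ and $F_k \subseteq \Mat_k(\bbC)$. At such a point it is the complexification of the map with unknowns in $F_k$. This proves (1), and (2) is (1) applied to $D^\top$.
\end{proof}

\section{The diagram of a lattice formula} \label{section:lattice}

\subsection{Lattice formulas and their linear systems}

Fix $b \geq 3$. A \defn{lattice formula} $\phi$ is an expression built from symbols $H_1, \ldots, H_S$ using two binary operations, \defn{join} $\vee$ and \defn{meet} $\wedge$. We view it as a rooted tree, whose \defn{leaves} are the occurrences of symbols. Given row vectors $v_1, \ldots, v_S \in F^{1 \times b}$, the \defn{value} of $\phi$ is the subspace of $F^b$ obtained by reading $H_s$ as $\ker v_s$, join as sum, and meet as intersection. Its \defn{expected dimension} is defined by $\edim H_s = b - 1$ and
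\[
	\edim(\phi \vee \psi) = \edim \phi + \edim \psi,
	\qquad
	\edim(\phi \wedge \psi) = \edim \phi + \edim \psi - b.
\]

Group the nodes of the tree into \defn{wires}, by placing every meet on the same wire as its two arguments. Each join then involves three distinct wires: the wire $w$ on which it lies, and the wires $w', w''$ of its arguments. Every wire other than that of the root is an argument of exactly one join. If $\phi$ has $J$ joins and $L$ leaves, then it has $2J + 1$ wires and $L - J - 1$ meets, so that
\begin{equation} \label{equation:edim}
	\edim \phi = b(J + 1) - L.
\end{equation}
We always assume that no symbol occurs twice on the same wire.

\begin{Definition} \label{definition:system}
	The \defn{linear system} of $\phi$ at $v$ has an unknown $\beta_w \in F^b$ for each wire $w$, and the following equations:
	\begin{enumerate}
		\item $v_s \beta_w = 0$, for each leaf $H_s$ on the wire $w$.
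		\item $\beta_w = \beta_{w'} + \beta_{w''}$, for each join with wires $w, w', w''$.
	\end{enumerate}
	Its solution space is denoted by $\Sol(\phi)$. We say that $\phi$ is \defn{nonsingular} at $v$ if $\edim \phi = 0$ and $\Sol(\phi) = 0$.
\end{Definition}

By \cref{equation:edim}, the number of scalar unknowns minus the number of scalar equations is $\edim \phi$. Nonsingularity is an open condition on $v$.

\begin{Lemma} \label{lemma:solutions}
	We have $\Sol(\phi) = 0$ if and only if the value of $\phi$ is zero and the sum taken at every join is direct.
\end{Lemma}
\begin{proof}
	We show by induction that evaluation on the root wire maps $\Sol(\phi)$ onto the value $W(\phi)$, with a kernel $N(\phi)$ which vanishes exactly when all the sums are direct. For a leaf the map is bijective. For a meet, $\Sol(\phi \wedge \psi)$ is the fibre product of $\Sol(\phi)$ and $\Sol(\psi)$ over $F^b$, so the image is $W(\phi) \cap W(\psi)$ and the kernel is $N(\phi) \oplus N(\psi)$. For a join, $\Sol(\phi \vee \psi) = \Sol(\phi) \oplus \Sol(\psi)$. The image is $W(\phi) + W(\psi)$, and the kernel is an extension of $W(\phi) \cap W(\psi)$ by $N(\phi) \oplus N(\psi)$.
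\end{proof}

The diagrams below produce the equations of the joins only with coefficients over which we have no control. Because the wires form a tree, this does no harm.

\begin{Lemma} \label{lemma:gains}
	Replace the equation of each join by
	\[
		h \beta_w + h' \beta_{w'} + h'' \beta_{w''} = 0,
	\]
	where $h, h', h''$ are nonzero elements of $F$, depending on the join, which commute with all entries of $v$. The new solution space is isomorphic to $\Sol(\phi)$.
\end{Lemma}
\begin{proof}
	Set $c_w = 1$ on the root wire. Working towards the leaves, at each join set $c_{w'} = -(h')^{-1} h c_w$ and $c_{w''} = -(h'')^{-1} h c_w$. Each $c_w$ is defined once, and commutes with the entries of $v$. The substitution $\beta_w = c_w \tilde\beta_w$ turns the new system into the original one.
\end{proof}

\subsection{The diagram}

\begin{Definition} \label{definition:diagram}
	Let $a \geq 2$. The diagram $D_a(\phi)$ has $a$ \defn{ground rows} $g_1, \ldots, g_a$, and one further row for each wire. Its columns are:
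	\begin{enumerate}
		\item For each symbol $H_s$, one column, with boxes in all the ground rows and in the wires on which $H_s$ occurs.
		\item For each join, $b$ identical columns, with boxes in its three wires and in the ground rows $g_3, \ldots, g_a$.
	\end{enumerate}
\end{Definition}

This diagram has $m = a + 2J + 1$ rows, $n = S + bJ$ columns, and $aS + L + (a+1)bJ$ boxes. Comparing with \cref{equation:edim} gives
\begin{equation} \label{equation:count}
	|D_a(\phi)| = an + bm - ab - \edim \phi.
\end{equation}
When $\edim \phi = 0$ we have $n \geq b$, and $D_a(\phi)$ has as many boxes as the $(a,b)$-hook. In a placement, we write $v_s$ for the vector on the column of $H_s$.

\begin{Theorem} \label{theorem:simulation}
	Suppose that $\edim \phi = 0$, let $D = D_a(\phi)$, and let $(u,v)$ be a placement with both $u$ and $v$ in general position. Then $\rho_D(u,v)$ is surjective if and only if $\phi$ is nonsingular at $v_1, \ldots, v_S$.
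\end{Theorem}
\begin{proof}
	Subtracting a trivial element of the kernel (\cref{equation:trivial}), we may restrict $\rho_D$ to the subspace where $\beta_g = 0$ for every ground row $g$, without changing its image. By \cref{equation:count} this subspace has dimension $|D|$. So $\rho_D$ is surjective if and only if the equations $u_i \alpha_j + v_j \beta_i = 0$, for $(i,j) \in D$, have no nonzero solution in this subspace. We eliminate the unknowns $\alpha_j$ one column at a time.

	In the column of $H_s$, the ground rows give $u_g \alpha_s = 0$ for all $g$, which says that $\alpha_s = 0$. The remaining boxes then give $v_s \beta_w = 0$ for each wire $w$ on which $H_s$ occurs.

	Now let $j$ be one of the columns of a join with wires $w, w', w''$. The vectors $u_i$ on its $a + 1$ rows satisfy a linear relation $\sum_i h_i u_i = 0$, unique up to a left scalar, with every $h_i$ nonzero. If $u$ has entries in $K$ we choose the $h_i$ in $K$, and otherwise $v$ has entries in $K$. In either case the $h_i$ commute with the entries of $v$. The equations $u_i \alpha_j = -v_j \beta_i$ of this column have at most one solution $\alpha_j$, and they have one exactly when $\sum_i h_i v_j \beta_i = 0$. Since $\beta$ vanishes on the ground rows, this condition reads
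	\[
		v_j \left( h_w \beta_w + h_{w'} \beta_{w'} + h_{w''} \beta_{w''} \right) = 0.
	\]
	The coefficients $h_i$ are the same for all $b$ columns of the join, and the corresponding $v_j$ form an invertible matrix. Together these columns therefore say that the vector in brackets is zero.

	What remains is the system of \cref{lemma:gains}, whose solution space is isomorphic to $\Sol(\phi)$.
\end{proof}

By \cref{section:division}, the hypothesis of general position may be dropped when we ask only for the existence of a placement.

\begin{Corollary} \label{corollary:simulation}
	Suppose that $\edim \phi = 0$, and let $D = D_a(\phi)$.
	\begin{enumerate}
		\item The map $\rho_D(u,v)$ is surjective for some $u$ over $K$ and $v$ over $F$ if and only if $\phi$ is nonsingular at some $v$ over $F$.
		\item The map $\rho_D(u,v)$ is surjective for some $u$ over $F$ and $v$ over $K$ if and only if $\phi$ is nonsingular at some $v$ over $K$.
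	\end{enumerate}
\end{Corollary}

\begin{Example} \label{example:pappus}
	Take $a = 2$ and $b = 3$, with five symbols $G, G', H_1, H_2, H_3$. Put $X_i = G \wedge H_i$ and $Y_i = G' \wedge H_i$, and let
	\[
		A = (X_3 \vee Y_1) \wedge H_2, \quad
		B = (X_2 \vee Y_3) \wedge H_1, \quad
		C = (X_1 \vee Y_2) \wedge H_3.
	\]
	The formula $\phi = (A \vee B) \wedge C$ has four joins and fifteen leaves, so $\edim \phi = 0$. Its diagram $D$ is shown below, where each of the last four columns is to be repeated three times.
	\[
	\begin{array}{c|ccccc|cccc}
		    & G & G' & H_1 & H_2 & H_3 & \times 3 & \times 3 & \times 3 & \times 3 \\ \hline
		g_1 & \square & \square & \square & \square & \square & & & & \\
		g_2 & \square & \square & \square & \square & \square & & & & \\
		X_1 & \square & & \square & & & & & \square & \\
		X_2 & \square & & & \square & & & \square & & \\
		X_3 & \square & & & & \square & \square & & & \\
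		Y_1 & & \square & \square & & & \square & & & \\
		Y_2 & & \square & & \square & & & & \square & \\
		Y_3 & & \square & & & \square & & \square & & \\
		A   & & & & \square & & \square & & & \square \\
		B   & & & \square & & & & \square & & \square \\
		C   & & & & & \square & & & \square & \square
	\end{array}
	\]
	It has $11$ rows, $17$ columns and $61$ boxes, and the hook is $\lambda = (17, 17, 3^9)$.

	For forms in general position, we may choose coordinates $y_1, y_2, y_3$ on $F^3$ so that $H_i$ is $y_i = 0$, while $G$ is $y_1 + y_2 + y_3 = 0$ and $G'$ is $s y_1 + t y_2 + y_3 = 0$, with $s, t \neq 0$. All four sums are direct, and in terms of the standard basis we find
	\[
		A = (e_1 - e_3 t) F, \qquad B = (e_3 - e_2 t^{-1} s) F, \qquad C = (e_1 - e_2 s) F.
	\]
	The subspace $A + B$ meets $H_3$ in $(e_1 - e_2 t^{-1} s t) F$. So $\phi$ is nonsingular if and only if $st \neq ts$; over a field, its singularity is Pappus' theorem. By \cref{lemma:hook} and \cref{corollary:simulation},
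	\[
		c_D^\lambda = 0, \qquad \text{while} \qquad c_{kD}^{k\lambda} \neq 0 \text{ for all } k \geq 2.
	\]
\end{Example}

\section{Universality of the vanishing problem} \label{section:arithmetic}

\subsection{Arithmetic by lattice formulas}

\begin{Lemma} \label{lemma:arithmetic}
	Let $b \geq 3$, and let $M$ be a square matrix of size $b - 1$ whose entries are arithmetic formulas in $x_1, \ldots, x_r$. One can construct in polynomial time a lattice formula $\phi_M$ with $\edim \phi_M = 0$, not depending on $F$, such that $\phi_M$ is nonsingular at some $v$ over $F$ if and only if $M(x)$ is invertible for some $x \in F^r$.
\end{Lemma}
\begin{proof}
	We use symbols $H_0, H_1, \ldots, H_b$ and $G_1, \ldots, G_r$. Call a choice of forms \defn{standard} if $H_i$ is $y_i = 0$ for $i \in [b]$, if $H_0$ is $y_1 + \cdots + y_b = 0$, and if the equation of each $G_s$ begins $x_s y_1 + y_2$ for some $x_s \in F$. Every $x \in F^r$ arises from a standard choice. Every choice in general position becomes standard after changing the basis of $F^b$ and rescaling the forms. It is therefore enough to find $\phi_M$ which is nonsingular at a standard choice exactly when $M(x)$ is invertible.

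	Say that a lattice formula \defn{constructs} a subspace if, at every standard choice, all its sums are direct, its value is that subspace, and its expected dimension is the dimension of that subspace. For distinct $i, j \in [b]$ and $s \in F$, set
	\[
		E_i = e_i F, \qquad P_{ij}(s) = (e_i - e_j s) F, \qquad Q_{ij}(s) = \{ y \mid y_j + s y_i = 0 \}.
	\]
	The following meets construct the basic points:
	\[
		E_i = \bigwedge_{l \in [b] \setminus \{i\}} H_l, \qquad
		P_{ij}(1) = H_0 \wedge \bigwedge_{l \in [b] \setminus \{i,j\}} H_l, \qquad
		P_{12}(x_s) = G_s \wedge \bigwedge_{l = 3}^b H_l.
	\]
	For distinct $i, j, l$ and all $s, t \in F$, we have
	\begin{align}
		Q_{ij}(s) &= P_{ij}(s) \vee \bigvee_{p \neq i,j} E_p, \label{equation:hyperplane} \\
		P_{il}(ts) &= \big( P_{ij}(s) \vee P_{jl}(t) \big) \wedge H_j, \label{equation:product} \\
		P_{ij}(s + t) &= \Big( \big( (P_{ij}(s) \vee E_l) \wedge Q_{il}(t) \big) \vee P_{jl}(1) \Big) \wedge H_l, \label{equation:sum} \\
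		P_{il}(-s) &= \Big( \big( (P_{ij}(s) \vee E_l) \wedge Q_{jl}(1) \big) \vee E_j \Big) \wedge H_j. \label{equation:negative}
	\end{align}
	Indeed, \cref{equation:product} follows from $(e_i - e_j s) + (e_j - e_l t)s = e_i - e_l ts$. The inner meet in \cref{equation:sum} is spanned by $e_i - e_j s - e_l t$, and the inner meet in \cref{equation:negative} by $e_i - e_j s + e_l s$. In all four identities, every sum is direct and every subformula has its expected dimension, for all values of $s$ and $t$.

	Taking $s = 1$ or $t = 1$ in \cref{equation:product} replaces either index of a point by an unused one. After at most three such steps, we have constructed $P_{ij}(x_s)$ for any given pair $i, j$. It follows by induction that for every arithmetic formula $f$ and every pair $i, j$, there are lattice formulas constructing $P_{ij}(f(x))$ and $Q_{ij}(f(x))$. Each operand occurs only once on the right of \cref{equation:hyperplane,equation:product,equation:sum,equation:negative}, so their size is at most a constant times $b^2$ times the size of $f$.

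	For $j \in [b-1]$, the formula $C_j = \bigwedge_{i=1}^{b-1} Q_{bi}(M_{ij})$ constructs the point spanned by $e_b - \sum_{i < b} e_i M_{ij}(x)$. Define
	\[
		\phi_M = (E_b \vee C_1 \vee \cdots \vee C_{b-1}) \wedge H_1 \wedge \cdots \wedge H_b.
	\]
	Formulas for points are only ever used as arguments of joins, so no symbol occurs twice on a wire. The expected dimension of $\phi_M$ is zero, and so is its value. Its outermost sums are all direct exactly when the columns of $M(x)$ are linearly independent. The claim follows from \cref{lemma:solutions}.
\end{proof}

\subsection{The main theorem}

\begin{Theorem} \label{theorem:main}
	Let $b \geq 3$, and let $M$ be a square matrix of size $b - 1$ whose entries are arithmetic formulas in $x_1, \ldots, x_r$. One can construct in polynomial time a diagram $D$ and a partition $\lambda = (n, n, b, \ldots, b)$ such that for every $k \geq 1$:
	\begin{enumerate}
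		\item $c_{kD}^{k\lambda} \neq 0$ if and only if $M(X_1, \ldots, X_r)$ is invertible for some complex $k \times k$ matrices $X_1, \ldots, X_r$.
		\item $c_{kD^\top}^{k\lambda^\top} \neq 0$ if and only if $\det M$ is a nonzero polynomial in commuting variables.
	\end{enumerate}
\end{Theorem}
\begin{proof}
	Let $D = D_2(\phi_M)$, and let $\lambda$ be the $(2,b)$-hook. By \cref{lemma:hook}, \cref{corollary:simulation} and \cref{lemma:arithmetic}, we have $c_{kD}^{k\lambda} \neq 0$ exactly when $M(x)$ is invertible for some $x \in F_k^r$. A square matrix over $F_k$ is invertible if and only if it is invertible over $F_k \otimes_\bbQ \bbC$, and $F_k$ is dense in $\Mat_k(\bbC)$. This gives (1). The same three results show that $c_{kD^\top}^{k\lambda^\top} \neq 0$ exactly when $M(x)$ is invertible for some $x \in \bbQ^r$, which gives (2).
\end{proof}

\begin{Corollary} \label{corollary:equivalence} \mbox{}
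	\begin{enumerate}
		\item Edmonds' problem and the problem of deciding whether $c_D^\lambda \neq 0$ reduce to one another.
		\item Edmonds' problem reduces to deciding whether $c_{kD}^{k\lambda} \neq 0$ for some $k \geq 1$.
		\item Formula identity testing reduces to deciding whether $c_D^\lambda \neq 0$ for partitions of the form $\lambda = (n, n, 3, \ldots, 3)$.
	\end{enumerate}
\end{Corollary}
\begin{proof}
	An affine-linear form with integer coefficients has an arithmetic formula of polynomial size. So the first part of \cref{theorem:main} with $k = 1$ reduces Edmonds' problem to the nonvanishing of $c_D^\lambda$, and the second part gives (2). For (3), take $M = \diag(f, 1)$.

	For the other reduction in (1), let $A$ be the $N \times N$ matrix whose determinant is $\Delta_{D,\lambda}$. Each entry is a product of two variables. Using one intermediate index for each entry, we may write $A = A_1 A_2$, where $A_1$ is $N \times N^2$, $A_2$ is $N^2 \times N$, and all their entries are variables or zero. Then
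	\[
		\det \begin{pmatrix} I & A_2 \\ A_1 & 0 \end{pmatrix} = \pm \Delta_{D,\lambda},
	\]
	and \cref{theorem:criterion} completes the proof.
\end{proof}

\begin{Corollary} \label{corollary:saturation}
	For every $t \geq 1$ there are a diagram $D$ and a partition $\lambda = (n, n, 3, \ldots, 3)$ such that $c_{kD}^{k\lambda} \neq 0$ if and only if $k > t$.
\end{Corollary}
\begin{proof}
	Take $M = \diag(f, 1)$, where $f = \sum_{\sigma \in \fS_{2t}} \sgn(\sigma)\, x_{\sigma(1)} \cdots x_{\sigma(2t)}$. By the Amitsur-Levitzki theorem \cite{AL50}, $f$ vanishes identically on $\Mat_k(\bbC)$ if and only if $k \leq t$. When $k > t$ it takes a nonzero value on the dense subset $F_k$, and this value is invertible. Now apply \cref{theorem:main}.
\end{proof}

\section{Matrix completion and rigidity} \label{section:rigidity}

\subsection{Birigidity matroids}

The \defn{$(a,b)$-birigidity matroid} $\cB_{a,b}$ over $K$ is the matroid on $[m] \times [n]$ in which $D$ is independent if $\rho_D(u,v)$ is surjective for some placement over $K$. It depends only on the characteristic of $K$. It has rank $an + bm - ab$, and every rectangle with $a + 1$ rows and $b + 1$ columns is a circuit \cite{KNN16}. When $a = b$, the map $\rho_D$ is the differential of $(u,v) \mapsto (u_i v_j^\top)_{(i,j) \in D}$. So in characteristic zero, $D$ is independent in $\cB_{a,a}$ exactly when generic complex values on $D$ can be completed to a matrix of rank at most $a$.

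\begin{Theorem} \label{theorem:birigidity}
	Fix $a \geq 2$ and $b \geq 3$.
	\begin{enumerate}
		\item Formula identity testing reduces to testing independence in $\cB_{a,b}$ in characteristic zero.
		\item For each prime $p$, there is a diagram which is a basis of $\cB_{a,b}$ in every characteristic except $p$, and is dependent in characteristic $p$.
		\item For suitable $m$ and $n$, there is a matroid on $[m] \times [n]$ of rank $an + bm - ab$, in which every $(a+1) \times (b+1)$ rectangle is a circuit, and whose independent sets strictly contain those of $\cB_{a,b}$ in characteristic zero.
	\end{enumerate}
\end{Theorem}
\begin{proof}
	For an arithmetic formula $f$, let $M = \diag(f, 1, \ldots, 1)$ have size $b - 1$, and let $D_f = D_a(\phi_M)$. By \cref{corollary:simulation} and \cref{lemma:arithmetic}, the map $\rho_{D_f}(u,v)$ is surjective for some $u$ over $K$ and $v$ over $F$ if and only if $f$ does not vanish identically on $F$. Taking $F = K$ gives (1). It also gives (2), with $f = 1 + \cdots + 1$ the sum of $p$ ones.

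	For (3), take $K = \bbR$, the quaternions $F = \bbH$, and $f = x_1 x_2 - x_2 x_1$. Choose a placement with $u$ real and $v$ quaternionic, generic enough that each of the finitely many maps $\rho_D$ has the greatest possible rank. The coordinates of $\rho_{[m] \times [n]}$ are vectors over $\bbH$, and so define a matroid. Real placements are among those allowed, so every independent set of $\cB_{a,b}$ is independent here. The diagram $D_f$ is independent here, but not in $\cB_{a,b}$.

	By \cref{equation:trivial}, a rectangle with $m' \geq a$ rows and $n' \geq b$ columns has rank at most $an' + bm' - ab$. This gives the total rank, and shows that each $(a+1) \times (b+1)$ rectangle is dependent. Its proper subsets are independent, since they are so in $\cB_{a,b}$.
\end{proof}

Part (3) disproves the conjecture of \cite{JT24} described in the introduction. For $(a,b) = (2,3)$, \cref{example:pappus} shows that it fails already on $[11] \times [17]$.

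\begin{Example}
	For $(a,b) = (2,3)$, let $\phi$ be the meet of the three formulas $(H_i \wedge H_j) \vee (H_k \wedge H_l)$, taken over the three ways of splitting $[4]$ into two pairs. Its diagram has $9$ rows, $13$ columns and $47$ boxes. If the four forms are $y_1, y_2, y_3$ and $y_1 + y_2 + y_3$, then the three joins have equations $y_1 + y_2$, $y_1 + y_3$ and $y_2 + y_3$. So this diagram is a basis exactly when the characteristic is not $2$.
\end{Example}

\begin{Remark}
	View a diagram as a bipartite graph. Up to signs, the birigidity map with $a = b = 3$ is then the map defining Kalai's $3$-hyperconnectivity matroid. A graph is independent in that matroid exactly when its exterior algebraic shift omits the edge $\{4,5\}$ \cite{Kal85}. So computing the exterior shift of a graph is also at least as hard as formula identity testing.
\end{Remark}

\subsection{Bar-joint frameworks}

We work in dimension five, using homogeneous coordinates in $E = \bbR^6$. Each vertex of a graph is identified with a vector of $E$, and the coordinates of all vertices are algebraically independent. A vertex $q$ has an unknown form $\xi_q$ in the five-dimensional space $q^\perp = \{ \xi \in E^* \mid \xi(q) = 0 \}$, and an edge $pq$ imposes the equation
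\begin{equation} \label{equation:edge}
	\xi_p(q) + \xi_q(p) = 0.
\end{equation}
These are the usual equations for an infinitesimal motion. Indeed, rescaling $q$ and $\xi_q$ together only rescales the equations, so we may suppose that $q = (\mathbf{q}, 1)$. Then $\xi_q(\mathbf{x}, t) = \dot{\mathbf{q}} \cdot (\mathbf{x} - t \mathbf{q})$ for a unique velocity $\dot{\mathbf{q}}$, and \cref{equation:edge} becomes $(\dot{\mathbf{p}} - \dot{\mathbf{q}}) \cdot (\mathbf{p} - \mathbf{q}) = 0$. The graph is \defn{independent} if its edge equations are linearly independent.

Our graphs will contain a \defn{ground}. This consists of a complete graph on six vertices $r_1, r_2, r_3, z_1, z_2, z_3$, together with further vertices $p_s$, each joined to five of those six. The ground is minimally rigid. Hence the solution space of its edges is the direct sum of the trivial motions of the whole graph, which satisfy every edge equation, and the assignments which vanish on the ground. So the whole graph is independent if and only if the remaining edge equations are independent when $\xi$ is set to zero on the ground. We make this substitution from now on.

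Let $U$ be the span of the $r_i$, and $Z$ the span of the $z_i$. Write $\bar q$ for the projection of $q$ to $U$ along $Z$. The \defn{signal} at a vertex $q$ is the restriction $\sigma_q = \xi_q|_U \in U^*$. Signals will play the part of the unknowns $\beta_w$, with $b = 3$.

To add signals we use complete bipartite graphs. The description of their motions by bilinear forms, which begins the next proof, is due to Bolker and Roth \cite{BR80} and to Whiteley \cite{Whi84}.

\begin{Lemma} \label{lemma:bipartite}
	Consider the complete bipartite graph on vertices $q_1, \ldots, q_7$ and $y_1, \ldots, y_6$ outside the ground, and let $\sum_i h_i q_i = 0$ be the linear relation among the $q_i$. The map sending a solution of its edge equations to
	\[
		(\xi_{q_1}, \xi_{q_2}, \sigma_{q_3}, \ldots, \sigma_{q_7}) \in q_1^\perp \times q_2^\perp \times (U^*)^5
	\]
	has a one-dimensional kernel, and its image is defined by the equation $\sum_{i=1}^7 h_i \sigma_{q_i} = 0$.
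\end{Lemma}
\begin{proof}
	For any solution and any $j$, we have $\sum_i h_i \xi_{q_i}(y_j) = -\xi_{y_j}(\sum_i h_i q_i) = 0$. Since the $y_j$ span $E$, it follows that $\sum_i h_i \xi_{q_i} = 0$. Hence there is a unique bilinear form $B$ on $E$ with $\xi_{q_i} = B(q_i, -)$ for all $i$, and the edge equations give $\xi_{y_j} = -B(-, y_j)$. Conversely, these formulas define a solution whenever $B(x,x) = 0$ at each of the thirteen vertices $x$. In particular, the image satisfies the stated equation.

	Now take data satisfying that equation. Extend $\sigma_{q_3}, \ldots, \sigma_{q_6}$ arbitrarily to forms on $E$, and define a form at $q_7$ by requiring $\sum_i h_i \xi_{q_i} = 0$. This form extends $\sigma_{q_7}$. We obtain a bilinear form $B$ with the given data, which satisfies $B(x,x) = 0$ at $q_1$ and $q_2$, though perhaps not at the other eleven vertices.

	Let $Q$ be the span of $q_1$ and $q_2$. The bilinear forms with the same data as $B$ are the $B + B'$ with $B'(Q, -) = 0$ and $B'(-, U) = 0$. Such $B'$ form a space of dimension $4 \cdot 3 = 12$. If one of them is skew-symmetric, then its radical contains the hyperplane $Q + U$, so it is zero. The quadratic forms $B'(x,x)$ therefore also make up a space of dimension $12$. This space depends only on $q_1$, $q_2$ and the $r_i$, so the other eleven vertices, being generic, impose independent conditions on it. Hence $B$ can be corrected to a solution, and the corrections form an affine line.
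\end{proof}

\begin{Definition}
	An \defn{adder} on three vertices $w, w', w''$ consists of two copies of the graph of \cref{lemma:bipartite}, with some further edges. In the first copy $q_1 = w'$, $q_2 = w''$, and $q_3$ is a new vertex $t$. In the second copy $q_1 = w$ and $q_2 = t$. All other vertices are new. Each of the nine remaining vertices of type $q_i$ is joined to $r_1, r_2, r_3$.
\end{Definition}

An adder has $22$ new vertices and $2 \cdot 42 + 27 = 111$ edges. The last $27$ edges say that the signals at those nine vertices vanish. Suppose that $\xi_w$, $\xi_{w'}$ and $\xi_{w''}$ are given. By \cref{lemma:bipartite}, the first copy has a one-dimensional family of solutions, in all of which $\sigma_t$ is the same combination of $\sigma_{w'}$ and $\sigma_{w''}$. Given any of these, the second copy has a one-dimensional family of solutions if $\sigma_t$ is a certain nonzero multiple of $\sigma_w$, and has none otherwise. So the given forms extend over the adder exactly when
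\begin{equation} \label{equation:adder}
	h \sigma_w + h' \sigma_{w'} + h'' \sigma_{w''} = 0,
\end{equation}
for certain nonzero constants $h, h', h''$, and the extensions then form a family of dimension two.

\begin{Theorem} \label{theorem:rigidity}
	For every fixed $d \geq 5$, formula identity testing reduces to deciding whether a graph is independent in the generic $d$-dimensional rigidity matroid.
\end{Theorem}
\begin{proof}
	A graph is independent in dimension $d$ if and only if its cone is independent in dimension $d + 1$ \cite{Whi83}, so we may take $d = 5$. Given an arithmetic formula $f$, apply \cref{lemma:arithmetic} with $b = 3$ and $M = \diag(f, 1)$. We obtain a lattice formula $\phi$ of expected dimension zero, which is nonsingular at generic real forms if and only if $f$ is a nonzero polynomial. Denote its symbols by $H_1, \ldots, H_S$.

	Form $\psi$ from $\phi$ by replacing each leaf $H_s$ with $(H_s \wedge T) \vee (H_s \wedge T')$, where $T$ and $T'$ are new symbols used nowhere else. At generic forms, this sum is direct and has the same value as $H_s$. Hence $\edim \psi = 0$, and by \cref{lemma:solutions}, $\psi$ is generically nonsingular if and only if $\phi$ is. Call the wires of the form $H_s \wedge T$ or $H_s \wedge T'$ \defn{outer}, and the other wires \defn{inner}. All leaves of $\psi$ lie on outer wires. Let $O$ and $I$ be the numbers of outer and inner wires, and $J$ the number of joins. Counting unknowns and equations in \cref{definition:system} gives
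	\begin{equation} \label{equation:wire-count}
		0 = \edim \psi = 3(I + O) - 2O - 3J = 3I + O - 3J.
	\end{equation}

	Build a graph as follows. Start with a ground having one vertex $p_s$ for each symbol $H_s$, and add a vertex for each wire of $\psi$. Attach an adder to the three wires of each join. Finally, join each outer wire carrying $H_s$ to $z_1, z_2, z_3$ and $p_s$. This takes polynomial time.

	We compare its edge equations with the linear system of $\psi$ on the three-dimensional space $U^*$. Interpret $H_s$ as evaluation at $\bar p_s$, and the new symbol on an outer wire $q$ as evaluation at $\bar q$. These forms are generic. At an outer wire $q$, the conditions are that $\xi_q$ vanishes on $Z$, $p_s$ and $q$. Such forms correspond bijectively to signals vanishing at $\bar p_s$ and $\bar q$, which are the equations of the two leaves. At an inner wire $q$, the restriction $q^\perp \to U^*$ is surjective with a kernel of dimension two. Each adder imposes \cref{equation:adder}, and contributes two further dimensions. By \cref{lemma:gains}, the solution space of the edge equations has dimension
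	\[
		\dim \Sol(\psi) + 2I + 2J.
	\]
	On the other hand, the number of unknowns minus the number of equations is
	\[
		5(I + O + 22J) - (4O + 111J) = 5I + O - J,
	\]
	which equals $2I + 2J$ by \cref{equation:wire-count}. So the graph is independent if and only if $\Sol(\psi) = 0$, and this holds exactly when $f$ is a nonzero polynomial.
\end{proof}

\begin{Remark}
	A test for generic rigidity yields a test for independence. Given a graph, start from the complete graph on its vertices, and delete the additional edges one at a time whenever rigidity is preserved. The number of additional edges which remain determines the rank of the original graph. So a deterministic polynomial-time test for rigidity in any one dimension $d \geq 5$ would give one for formula identity testing.

	Conversely, independence in a rigidity or birigidity matroid is the full rank of a matrix of linear forms, and so reduces to Edmonds' problem. Determinants have arithmetic formulas of size $N^{O(\log N)}$ \cite{Ber84}. Hence, under reductions running in quasi-polynomial time, the following are all equivalent to Edmonds' problem: the nonvanishing of $c_D^\lambda$ for $\lambda = (n, n, 3, \ldots, 3)$, independence for rank three matrix completion, and independence for generic rigidity in dimension five.
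\end{Remark}

\end{document}
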